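\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,slashed}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\bg}{\mathbf g}
\newcommand{\Lb}{\underline L}
\newcommand{\Nd}{\slashed\nabla}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Rs}{\mathsf R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Vacuum black holes without singularities or trapped surfaces}
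\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth, complete, asymptotically flat vacuum initial data on $\R^3$ whose maximal future development is an extremal Kerr black hole containing neither a singularity nor a trapped surface. The whole future boundary of the interior is a Cauchy horizon. It closes off at a regular centre, and the metric extends across it as a smooth vacuum solution. For subextremal Kerr black holes near extremality we obtain the same picture with trapped surfaces, so that the incompleteness in Penrose's theorem is caused by the Cauchy horizon alone. To our knowledge these are the first one-ended vacuum black holes whose entire future boundary is known.

The main step is a characteristic gluing construction which reaches the extremal Kerr horizon while keeping the ingoing expansion negative. We relax the null constraint equations to a matrix inequality, solve the inequality, and recover vacuum solutions by cross-polarised high-frequency waves.
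\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Black holes, trapped surfaces and singularities are expected to occur together. This paper shows that the first can occur without the other two, for the Einstein vacuum equations and for initial data on $\R^3$.

Our main result (Theorem~\ref{thm:A}) is a one-ended spacetime whose exterior is exactly extremal Kerr and whose interior is regular. It has the following features.
\begin{itemize}
\item \emph{The whole interior is described.} Every incomplete future causal geodesic ends on a Cauchy horizon, across which the metric is smooth.
\item \emph{There are no trapped surfaces.} This holds for closed surfaces of every shape, anywhere in the future development.
\item \emph{There is no matter and no symmetry.} In vacuum, a regular centre and nonzero angular momentum are incompatible with axisymmetry. The angular momentum is carried by gravitational waves behind the horizon.
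\item \emph{The data are $C^\infty$}, and equal to Kerr data outside a ball that lies inside the black hole.
\end{itemize}

\subsection{Black hole interiors}
By Penrose's theorem \cite{Pen}, a vacuum development of asymptotically flat data which contains a trapped surface is geodesically incomplete. The theorem does not say why. In Kerr the reason is a smooth Cauchy horizon, but Kerr has no complete one-ended slice. One may therefore ask whether a regular centre forces a true singularity, and whether it forces a black hole to contain trapped surfaces.

\emph{Vacuum.} One-ended vacuum black holes were constructed by Li and Mei \cite{LM}, building on Christodoulou \cite{Chr} and Li and Yu \cite{LY}, and by Kehle and Unger \cite{KU23}. Czimek \cite{Cz} recently obtained extremal Kerr in this way and disproved the third law of black hole thermodynamics in vacuum. These works leave part of the interior undetermined. The third-law counterexample of \cite{Cz} contains trapped surfaces by design. For perturbations of subextremal Kerr, the Cauchy horizon persists near timelike infinity \cite{DL} and generically becomes singular \cite{LS,Gu}.

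\emph{Spherical symmetry.} More is known for charged matter. For the charged scalar field, Van de Moortel \cite{VdM} proved that a weakly singular Cauchy horizon cannot close off a one-ended spacetime. Kehle and Unger \cite{KU22} showed that a regular one can, using characteristic gluing with the direction of time reversed. This is the closest earlier result, and we use their idea of reversing time.

\emph{Extremal critical collapse.} Kehle and Unger \cite{KU24} also proved that, for the Einstein--Maxwell--Vlasov system, extremal black holes without trapped surfaces lie on the threshold between collapse and dispersion. They conjectured that extremal Kerr plays this role in vacuum. As they observe, a solution on the threshold cannot contain a trapped surface. We know of no earlier one-ended vacuum black hole that was shown to meet this necessary condition.

\subsection{Main results}
A \emph{closed trapped surface} is a compact spacelike surface without boundary both of whose future null expansions are negative. We write $r_\pm=M\pm\sqrt{M^2-a^2}$, and $v_K$, $u_K$ for the ingoing and outgoing Kerr times.

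\begin{maintheorem}[A black hole without singularities or trapped surfaces]\label{thm:A}
Let $a=M>0$. There are smooth complete vacuum initial data on $\Sigma\cong\R^3$, equal to a Boyer--Lindquist slice of Kerr with parameters $(M,a)$ near infinity, whose maximal future development $\Mcal$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{Black hole.} Future null infinity is complete and the black hole region is nonempty. The exterior and the event horizon are exactly those of Kerr, to the future of a spacelike slice.
\item \emph{No singularity.} There is a smooth vacuum extension of $\Mcal$ in which the future boundary of $\Mcal$ is a Cauchy horizon $\Ccal$. Every future inextendible causal geodesic of $\Mcal$ is either future complete or has an endpoint on $\Ccal$.
\item \emph{The Cauchy horizon closes off.} Outside a compact set, $\Mcal\cup\Ccal$ is isometric to a part of Kerr on which $r$ has a positive lower bound, and $\Ccal$ is the Kerr Cauchy horizon there. In particular, every scalar curvature invariant is bounded on $\Mcal$.
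\item \emph{No trapped surface.} $\Mcal$ contains no closed trapped surface.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}[Trapped surfaces without singularities]\label{thm:B}
There is $a_0<1$ such that for $a_0M<a<M$ there are initial data as in Theorem~\ref{thm:A} for which \textup{(i)--(iii)} hold and $\Mcal$ contains closed trapped surfaces.
\end{maintheorem}

Thus the conclusion of Penrose's theorem cannot be improved to a curvature singularity, even for vacuum data on $\R^3$. Both theorems follow from a gluing result. The notation $(\gamma,\chi,\beta,N)$ is explained in Section~\ref{sec:hier}; $N$ is the ingoing null second fundamental form, and $\mathring\gamma$ is the unit round metric.

\begin{maintheorem}[Gluing with negative ingoing expansion]\label{thm:C}
Let $0<m<\frac14$ and $\varepsilon>0$. There is $a_0<1$ such that, for $a_0<a\le1$, some smooth vacuum spacetime contains in its interior a compact null hypersurface $\Hcal$, foliated by spheres, with the following properties.
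\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{End.} A two-sided neighbourhood of a final segment of $\Hcal$ is isometric to a neighbourhood of $\{r=r_-,\ |v_K|\le2\}$ in the ingoing chart of Kerr with parameters $(1,a)$. There the spheres are the level sets of $v_K$.
\item \emph{Sign.} Every sphere of the foliation has $\tr N<0$.
\item \emph{Start.} There is an earlier sphere $S_0$, in the interior of $\Hcal$, whose data $(\gamma,\chi,\beta,N)$ are $\varepsilon$-close in $C^4(S^2)$ to
\begin{equation}\label{eq:schw}
 \big(\mathring\gamma,\ \sqrt{1-2m}\,\mathring\gamma,\ 0,\ -\sqrt{1-2m}\,\mathring\gamma\big),
\end{equation}
after constant rescalings of the metric and of the null normals.
\end{enumerate}
\end{maintheorem}

The data \eqref{eq:schw} are those of the sphere $r=1$ in Schwarzschild of mass $m$. The gluing theorem of \cite{Cz} is exact at both ends, but it has finite regularity, does not control the sign of $\tr N$, and does not give a Kerr neighbourhood behind the horizon. We do not use that theorem. We do use the linear surjectivity result at its core (Lemma~\ref{lem:range}).

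\emph{What is not proved.} The vacuum conjecture of \cite{KU24} remains open. We do not show that nearby data disperse, and our initial slice already meets the black hole, as it does not arise from a collapse that we control. We do not know whether Theorem~\ref{thm:B} holds for slow rotation. The examples are special and do not contradict strong cosmic censorship for generic data.

\subsection{The difficulties}
\emph{A sign.} After time reversal, a sphere of $\Hcal$ with $\tr N>0$ and positive outgoing expansion would be trapped. So $\tr N<0$ must hold throughout. But the radiation that supplies angular momentum increases $N$, and the geometric term that decreases $N$ vanishes at the extremal horizon. Near extremality the gain and the loss have the same order, and their constants must be compared.

\emph{A smooth centre.} We control only first derivatives of the metric at $S_0$. The higher transversal derivatives may be large, and the corresponding radiation focuses at the tip of the Cauchy horizon. There the metric is only known to be $C^0$-close to the flat one, so trapped surfaces cannot be excluded by a pointwise perturbation argument.

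\subsection{Strategy of the proof}
\begin{enumerate}[label=\textup{Step~\arabic*.},leftmargin=4.2em]
\item \emph{Relaxation} (Section~\ref{sec:waves}). Any nonnegative source in the null constraint equations can be simulated by vacuum waves. This is an instance of high-frequency backreaction \cite{CB,Bur,LR,Tou}, which was first used for gluing in \cite{CR}. We choose the polarisation so that $\tr N$ does not oscillate at leading order.
\item \emph{A relaxed bridge} (Section~\ref{sec:bridge}). We pass slowly through stable marginally trapped geometries, in the spirit of the collars of \cite{MS} and the neck of \cite{Cz}. One explicit impulse then reaches the extremal horizon.
\item \emph{A two-sided neighbourhood} (Section~\ref{sec:strip}). We solve the characteristic problem from a hypersurface slightly behind the horizon.
\item \emph{The centre} (Section~\ref{sec:centre}). We fill in $S_0$ by a smooth vacuum ball that is small in $H^{9/4}$. A volume comparison excludes trapped surfaces in its development.
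\item \emph{Time reversal} (Section~\ref{sec:global}). The hypersurface $\Hcal$ becomes part of the Cauchy horizon, and optical functions exclude the remaining trapped surfaces.
\end{enumerate}

\subsection{Outline}
Section~\ref{sec:null} fixes notation. Sections~\ref{sec:waves}--\ref{sec:strip} prove Theorem~\ref{thm:C}, and Sections~\ref{sec:centre} and~\ref{sec:global} deduce Theorems~\ref{thm:A} and~\ref{thm:B}. By scaling we take $M=1$.

\section{Null hypersurfaces and the relaxed constraint hierarchy}\label{sec:null}

\subsection{The hierarchy}\label{sec:hier}
Let $\Hcal\cong[v_0,v_1]\times S^2$ be a null hypersurface with future generator $L=\partial_v$. Let $\Lb$ be the other null normal of the spheres, with $\bg(L,\Lb)=-2$. Write $\gamma$ for the induced metric, $\Nd$ and $K$ for its connection and Gauss curvature, and $D$ for $\partial_v$ acting on components. For $Y,Z$ tangent to the spheres, put
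\begin{gather*}
 \chi=\tfrac12D\gamma=\tfrac12\theta\gamma+\sigma,\qquad \tr\sigma=0,\qquad \nabla_LL=\kappa L,\\
 \beta(Y)=-\tfrac12\bg(\nabla_YL,\Lb),\qquad N(Y,Z)=\bg(\nabla_Y\Lb,Z).
\end{gather*}
In \cite{Cz}, $\theta,\sigma,\kappa,\beta,N$ are called $\Omega\tr\chi$, $\Omega\hat\chi$, $2\omega$, $\underline\eta$, $\Omega^{-1}\underline\chi$. A hat denotes the tracefree part. Define
\[
 \Ecal(\gamma,\beta)_{AB}=\Nd_A\beta_B+\Nd_B\beta_A+2\beta_A\beta_B-K\gamma_{AB}.
\]
Given a symmetric two-tensor $\Rs$ on $\Hcal$, the \emph{source}, consider
\begin{align}
 D\theta&=\kappa\theta-\tfrac12\theta^2-|\sigma|^2-\Rs_{LL},\label{eq:1}\\
 D\beta_A&=-(\Div\sigma)_A+\tfrac12\Nd_A\theta-\theta\beta_A+\Nd_A\kappa+\Rs_{LA},\label{eq:2}\\
 DN_{AB}&=\big(-\kappa N+\tfrac12\theta\hat N+(\sigma,\hat N)\gamma+\tfrac12(\tr N)\sigma+\Ecal\big)_{AB}+\Rs_{AB}.\label{eq:3}
\end{align}
In a vacuum spacetime these hold with $\Rs=0$ \cite[Proposition~2.6]{Cz}. In that case
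\begin{equation}\label{eq:trN}
 D\tr N=-(\kappa+\theta)\tr N+\tr\Ecal,\qquad \tr\Ecal=2\big(\Div\beta+|\beta|^2-K\big).
\end{equation}

Write $\gamma=\phi^2\gamma_c$, where the \emph{seed} $\gamma_c$ has an area form independent of $v$. Then $\theta=2D\phi/\phi$ and $\sigma=\frac12\phi^2D\gamma_c$. The quantity $|\sigma|^2$ depends only on the seed, and \eqref{eq:1} reads
\begin{equation}\label{eq:phi}
 D^2\phi=\kappa D\phi-\tfrac12\big(|\sigma|^2+\Rs_{LL}\big)\phi .
\end{equation}
Given $(\gamma_c,\kappa,\Rs)$, the equations \eqref{eq:phi}, \eqref{eq:2}, \eqref{eq:3} are therefore successive linear ordinary differential equations for $\phi$, $\beta$ and $N$.

The equations are invariant under the \emph{boost} $L\mapsto BL$, where $B>0$ is constant. It multiplies $\theta,\sigma,\kappa$ by $B$ and $N$ by $B^{-1}$, and fixes $\gamma$, $\beta$ and the tensor $\Rs$.

\subsection{Relaxed solutions}
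\begin{definition}
A \emph{relaxed solution} is a tuple $(\gamma,\kappa,\beta,N)$, smooth on each of finitely many consecutive closed $v$-intervals and with $\gamma$ continuous, such that:
\begin{enumerate}[label=(\alph*)]
\item on each interval, \eqref{eq:1}--\eqref{eq:3} hold with a positive semidefinite $\Rs$;
\item at each break point the jumps, later value minus earlier value, satisfy
\begin{equation}\label{eq:jump}
 -[\theta]\,dv\otimes dv+dv\otimes[\beta]+[\beta]\otimes dv+[N]\ \ge\ 0 .
\end{equation}
\end{enumerate}
\end{definition}
The tensor in \eqref{eq:jump} is the Dirac mass of the source at the break point. The jumps of $\sigma$ and $\kappa$ are unrestricted. An inequality for a relaxed solution is understood to include the one-sided limits.

\subsection{The extremal Kerr horizon}
Let $z=\cos\vartheta$ and $w=1+z^2$. Let $\psi$ be the co-rotating angle, $X=\partial_\psi$, and
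\[
 \gamma_H=\frac{w}{1-z^2}\,dz^2+\frac{4(1-z^2)}w\,d\psi^2,\qquad
 \beta_H=\frac zw\,dz-\frac{2(1-z^2)}{w^2}\,d\psi .
\]
Foliate the horizon of extremal Kerr by the level sets of $v_K$, and take for $L$ the Killing generator divided by a constant $b>0$. By \cite[Section~4]{Cz} its data are
\begin{equation}\label{eq:hor}
 \gamma=\gamma_H,\quad \theta=\sigma=\kappa=0,\quad \beta=\beta_H,\quad N=bN_H,\qquad \tr N_H=-\frac4w,
\end{equation}
for a fixed tensor $N_H$, and $\Ecal(\gamma_H,\beta_H)=0$. The area form is $d\mu=2\,dz\,d\psi$, and $X^\flat=dw-2w\beta_H$.

For a one-form $\zeta$, a tracefree symmetric tensor $k$ and a symmetric tensor $T$, set
\[
 \Lcal\zeta=\frac d{dt}\Big|_0\Ecal(\gamma_H,\beta_H+t\zeta),\qquad
 Ek=\frac d{dt}\Big|_0\Ecal\big(\gamma_H+tk,\beta_H-\tfrac t2\Div k\big),
\]
and $\Lambda(T)=\int w\tr T\,d\mu$. Since $\tr\Lcal\zeta=2\Div\zeta+4(\beta_H,\zeta)$, integration by parts gives
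\begin{equation}\label{eq:LL}
 \Lambda(\Lcal\zeta)=-2\int\zeta(X)\,d\mu .
\end{equation}

\begin{lemma}[{\cite[Section~9, Corollary~9.16]{Cz}}]\label{lem:range}
The operator $(k,f)\mapsto Ek+\Lcal(df)$ is elliptic and its range is $\ker\Lambda$. In particular, every smooth $T$ with $\Lambda(T)=0$ equals $Ek+\Lcal(df)$ for smooth $k$ and $f$.
\end{lemma}

\section{Realising relaxed solutions by gravitational waves}\label{sec:waves}

\subsection{The statement}
\begin{proposition}\label{prop:real}
Consider a relaxed solution on $[v_0,v_1]$ with $\tr N<0$. Let $I_0\ni v_0$ and $I_1\ni v_1$ be compact intervals near which it is smooth and has zero source. Then there is a sequence of smooth solutions of \eqref{eq:1}--\eqref{eq:3}, with $\Rs=0$ and $\tr N<0$, which equal the relaxed solution on $I_1$ and converge to it in $C^\infty$ on $I_0$.
\end{proposition}

We make three successive approximations. Each changes $(\gamma_c,\kappa,\Rs)$ only outside $I_0\cup I_1$, and each time we integrate backwards from the given values at $v_1$.

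\subsection{Smoothing and decomposing the source}
Replace each Dirac mass \eqref{eq:jump} by the same tensor times a nonnegative bump in $v$ of integral one and width $\epsilon$. In the $\epsilon$-neighbourhood of each break point, cut off the rest of $\Rs$, and smooth $\gamma_c$ and $\kappa$. We do this keeping the area form of $\gamma_c$, and keeping $\gamma_c$, $D\gamma_c$ and $\kappa$ bounded in every $C^j(S^2)$.

In these layers all terms on the right of \eqref{eq:1}--\eqref{eq:3} are bounded, except the bump. So $\gamma$ is constant there up to $o(1)$, and $(\theta,\beta,N)$ is a convex combination of its two one-sided limits up to $o(1)$, in every $C^j(S^2)$. Outside the layers the solutions converge by continuous dependence. Hence $\tr N<0$ persists, and we may assume that the relaxed solution is smooth.

Next let $\eta(v)$ be a cutoff which vanishes near $I_0\cup I_1$ and equals one on the support of $\Rs$. Replace $\Rs$ by $\eta^2(\Rs+\epsilon e)$, where $e$ is a fixed Riemannian metric on $\Hcal$. For small $\epsilon$ this is a small smooth change. We claim that the new source is a finite sum
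\begin{equation}\label{eq:nash}
 \Rs=\sum_ja_j^2\,(dv+\xi_j)\otimes(dv+\xi_j),\qquad \xi_j=d\psi_j,\quad \psi_j\in C^\infty(S^2),
\end{equation}
where $a_j$ is smooth, vanishes where $\eta$ does, and $\xi_j\ne0$ on its support.

This is Nash's decomposition \cite{Nash}. At a given point, a positive definite form is a positive combination of six squares $\ell_i\otimes\ell_i$ which form a basis of the symmetric tensors. After a small perturbation and a rescaling, $\ell_i=dv+\xi_i$ with $\xi_i\ne0$. Choose functions on $S^2$ with these differentials at the point. The six coefficients remain smooth and positive nearby. A partition of unity by squares gives \eqref{eq:nash}.

\subsection{Two-scale expansions}
Denote the smooth solution with source \eqref{eq:nash} by bars. On the support of $a_j$ let $(e_j,e_j')$ be the oriented $\bar\gamma$-orthonormal coframe with $\xi_j=|\xi_j|e_j$. Put
\[
 A_j=2a_j(e_j\otimes e_j'+e_j'\otimes e_j),\qquad\text{so that}\qquad
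 \tr A_j=0,\quad |A_j|^2=8a_j^2,\quad A_j(\xi_j,\xi_j)=0 .
\]
Choose rationally independent numbers $\omega_j$, and let $\Theta_j=\omega_j(v+\psi_j)/\lambda$. We keep $\kappa$, and solve the equations \emph{without source} for the seed
\[
 \gamma_c^\lambda=\bar\gamma_c\exp\big(\bar\gamma^{-1}k^\lambda\big),\qquad
 k^\lambda=\lambda\sum_j\omega_j^{-1}A_j\sin\Theta_j .
\]

Say that a family $Y^\lambda$ has \emph{order $p$} if there are trigonometric polynomials $Y_q$ in $\Theta=(\Theta_j)$, $q\ge p$, with smooth coefficients on $\Hcal$, such that:
\begin{itemize}
\item $Y^\lambda-\sum_{q<n}\lambda^qY_q=O(\lambda^{n-i})$ in $C^i$, for all $n$ and $i$;
\item the oscillating parts $\tilde Y_q=Y_q-\av{Y_q}$ vanish outside the support of $\eta$.
\end{itemize}
Here $\av\cdot$ is the mean over $\Theta$. Orders add under products, and a derivative lowers the order by at most one. Means commute with derivatives, order by order. A smooth function of a family of order zero with $\tilde Y_0=0$ again has order zero.

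\begin{lemma}\label{lem:ode}
Let $\mathsf A$ have order $0$, and let $\mathsf B$ have order $-1$ with $\av{\mathsf B_{-1}}=0$. The solution of $DY=\mathsf AY+\mathsf B$ with fixed smooth data at $v_1$ has order $0$, and
\[
 \omega\cdot\partial_\Theta\tilde Y_0=\mathsf B_{-1},\qquad D\av{Y_0}=\av{\mathsf A_0Y_0+\mathsf B_0}.
\]
\end{lemma}
\begin{proof}
With $D$ acting on the coefficients, the formal equation at order $q\ge-1$ is
\[
 \omega\cdot\partial_\Theta Y_{q+1}+DY_q=\sum_{i+j=q}\mathsf A_iY_j+\mathsf B_q .
\]
For $q\ge0$ its mean is a linear equation for $\av{Y_q}$, which we solve from $v_1$. Its oscillating part determines $\tilde Y_{q+1}$, because rational independence makes $\omega\cdot\partial_\Theta$ invertible on trigonometric polynomials of mean zero. This last operation is local in $v$, which gives the support condition.

The sum up to order $n$ solves the equation with an error $O(\lambda^{n-i})$ in $C^i$. Since $\mathsf A$ is bounded and its $i$-th derivatives are $O(\lambda^{-i})$, Gronwall's inequality gives the same bound for the difference from the true solution. As $n$ is arbitrary, the lemma follows.
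\end{proof}

\subsection{The averaged equations}
We apply Lemma~\ref{lem:ode} three times. Products of terms with different indices $j$ have mean zero, so we compute the quadratic terms for one index and omit it.

\emph{The area.} At order zero, $|\sigma|^2=|\bar\sigma+\frac12\sum A_j\cos\Theta_j|^2$, with mean $|\bar\sigma|^2+\sum a_j^2$. Apply the lemma to \eqref{eq:phi}, written as a system for $(\phi,D\phi)$. Then $\phi_0$ does not oscillate and solves \eqref{eq:phi} with $\Rs_{LL}=\sum a_j^2$. So $\phi_0=\bar\phi$ and $\theta_0=\bar\theta$. The oscillating part of $\theta$ has order $1$, and that of $\phi$ has order $2$. In particular $\gamma_0=\bar\gamma$, and at order zero
\[
 \tilde\sigma_0=\tfrac12\sum A_j\cos\Theta_j,\qquad
 (\partial_A\gamma)_0=\partial_A\bar\gamma+\sum(\xi_j)_AA_j\cos\Theta_j .
\]

\emph{The torsion.} The only term of order $-1$ in \eqref{eq:2} comes from $-\Div\sigma$. It gives
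\[
 \tilde\beta_0=-\tfrac12\sum(A_j\cdot\xi_j)\cos\Theta_j=-\sum a_j|\xi_j|\,e_j'\cos\Theta_j .
\]
In local coordinates,
\[
 (\Div\sigma)_A=\partial_B\sigma^B{}_A+\sigma^B{}_A\,\partial_B\log\sqrt{\det\gamma}-\tfrac12\sigma^{BC}\partial_A\gamma_{BC}.
\]
At order zero $\partial\log\sqrt{\det\gamma}$ does not oscillate, so the first two terms have their barred means. The last term has the additional mean $-\frac18|A|^2\xi=-a^2\xi$. Hence $\av{\beta_0}$ solves \eqref{eq:2} with $\Rs_{LA}=\sum a_j^2(\xi_j)_A$, and $\av{\beta_0}=\bar\beta$.

\emph{The ingoing second fundamental form.} The term of order $-1$ in $K$ comes from $\frac12\Div\Div k^\lambda$. It vanishes because $A_j(\xi_j,\xi_j)=0$, so $K$ has order zero. Locally, $K\,d\mu_\gamma$ is the exterior derivative of a connection form which is linear in $\partial\gamma$, with coefficients depending smoothly on $\gamma$. Therefore $\av{K_0}=\bar K$.

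The only term of order $-1$ in \eqref{eq:3} is thus the symmetrised derivative of $\beta$. It gives
\begin{equation}\label{eq:Nosc}
 \tilde N_0=-\tfrac12\sum|\xi_j|^2A_j\cos\Theta_j ,
\end{equation}
which is tracefree. The oscillating part of the Christoffel symbols at order zero is
\[
 \tilde\Gamma^C_{AB}=\tfrac12\big(\xi_AA^C{}_B+\xi_BA^C{}_A-\xi^CA_{AB}\big)\cos\Theta,
 \qquad \tilde\Gamma^Ce'_C=2a|\xi|\,e\otimes e\,\cos\Theta .
\]
So exactly three quadratic terms in \eqref{eq:3} have a nonzero mean:
\begin{align*}
 \av{(\tilde\sigma_0,\tilde N_0)}\bar\gamma&=-a^2|\xi|^2(e\otimes e+e'\otimes e'),\\
 2\av{\tilde\beta_0\otimes\tilde\beta_0}&=a^2|\xi|^2\,e'\otimes e',\\
 -2\av{\tilde\Gamma^C(\tilde\beta_0)_C}&=2a^2|\xi|^2\,e\otimes e .
\end{align*}
Their sum is $a^2\xi\otimes\xi$. Hence $\av{N_0}$ solves \eqref{eq:3} with the source \eqref{eq:nash}, and $\av{N_0}=\bar N$.

By \eqref{eq:Nosc}, $\tr N^\lambda\to\tr\bar N$ uniformly as $\lambda\to0$. On $I_1$ nothing has changed. On $I_0$ all oscillating parts vanish, so the solution differs from the barred one by $O(\lambda)$ in every $C^i$. This proves Proposition~\ref{prop:real}.\qed

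\section{A relaxed bridge to the extremal horizon}\label{sec:bridge}

\subsection{The statement}
\begin{proposition}\label{prop:bridge}
Let $0<m<\frac14$. There is a relaxed solution on an interval $[v_0,3]$, with $\tr N<0$, such that:
\begin{enumerate}[label=(\alph*)]
\item on $[0,3]$ it is the extremal horizon \eqref{eq:hor}, with $b\le\frac14$;
\item on an initial interval it is an outgoing Schwarzschild cone, whose interior contains a sphere with ratio $m$ of mass to area radius.
\end{enumerate}
\end{proposition}

We construct the pieces in reverse order.

\subsection{The last step}\label{sec:last}
Put
\[
 \xi=-w^{-1}X^\flat,\qquad P=\tfrac13\Big(\xi\otimes\xi+\frac1{2w}\gamma_H\Big)>0 .
\]
Since $|X|^2=4(1-z^2)/w$ and $\int_{-1}^1(1-z^2)w^{-2}\,dz=1$, we have
\[
 \int\xi(X)\,d\mu=-16\pi,\quad \int\beta_H(X)\,d\mu=-8\pi,\quad \Lambda(\xi\otimes\xi)=16\pi,\quad \Lambda(P)=8\pi .
\]
By \eqref{eq:LL}, $\Lambda(\Lcal(-\xi-v\beta_H))=-8\pi(4+2v)$. Lemma~\ref{lem:range} therefore gives smooth $k_*(v)$ and $f_*(v)$, affine in $v$, with
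\begin{equation}\label{eq:design}
 \Lcal(-\xi-v\beta_H)+Ek_*+\Lcal(df_*)=-(4+2v)P .
\end{equation}
Multiply $k_*$ and $f_*$ by a cutoff with values in $[0,1]$, which equals one on $[-1,-\tau]$ and vanishes near $v=0$. Call the results $k$ and $f$.

For small $\delta>0$ we use on $[-1,0]$ the free data
\[
 \gamma_c=\gamma_H\exp(\delta\gamma_H^{-1}k),\qquad \kappa=\delta\,Df,\qquad \Rs=0,
\]
and solve \eqref{eq:1} and \eqref{eq:2} backwards from
\[
 \gamma(0)=\gamma_H,\qquad \theta(0^-)=\delta,\qquad \beta(0^-)=\beta_H-\delta\xi .
\]
For fixed $\tau$, up to errors $O(\delta^2)$ in every $C^j$,
\[
 \theta=\delta,\qquad \gamma=(1+\delta v)\gamma_H+\delta k,\qquad
 \beta=\beta_H+\delta\big(-\xi-v\beta_H-\tfrac12\Div k+df\big).
\]
The tensor $\Ecal$ does not change when $\gamma$ is multiplied by a constant. So $\Ecal=\delta\dot\Ecal+O(\delta^2)$, where $\dot\Ecal$ is the left side of \eqref{eq:design} with $(k,f)$ in place of $(k_*,f_*)$. It is bounded independently of $\tau$, and equals $-(4+2v)P$ on $[-1,-\tau]$. In particular, for small $\delta$,
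\begin{equation}\label{eq:stable}
 \tr\Ecal<0\quad\text{on }[-1,-\tau].
\end{equation}

Now solve \eqref{eq:3} forwards from any $N(-1)$ with
\begin{equation}\label{eq:Nstart}
 \tr N(-1)<0,\qquad |N(-1)|\le\delta^2 .
\end{equation}
By \eqref{eq:trN} and \eqref{eq:stable}, $\tr N<0$ on $[-1,-\tau]$. Since $\int_{-1}^0(4+2v)\,dv=3$,
\begin{equation}\label{eq:Nend}
 N=-\delta\Big(\xi\otimes\xi+\frac1{2w}\gamma_H+O(\tau)+O_\tau(\delta)\Big)\quad\text{on }[-\tau,0].
\end{equation}

Fix $b_0>0$ so small that $b_0N_H+\frac1{2w}\gamma_H$ is positive definite. On $[0,3]$ take \eqref{eq:hor} with $b=b_0\delta$. At $v=0$ the tensor in \eqref{eq:jump} is
\[
 \delta\,(dv+\xi)\otimes(dv+\xi)+\delta\Big(b_0N_H+\frac1{2w}\gamma_H+O(\tau)+O_\tau(\delta)\Big),
\]
where the last bracket has only angular components. Choose first $\tau$ and then $\delta$ small. Then this tensor is nonnegative, \eqref{eq:Nend} is negative definite, and $b\le\frac14$.

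The comparison of constants mentioned in the introduction is the inequality $3>2$. In units of $8\pi\delta$, the interval $[-1,0]$ lowers $\Lambda(N)$ by $3$, while the impulse that supplies the missing angular momentum must raise it by only $2$.

\subsection{The quasi-static stage}
Let $(\gamma_1,\beta_1)$ be the data just obtained at $v=-1$. By uniformisation, $\gamma_1=e^{2h}\gamma_0$ with $\gamma_0$ of curvature one. Choose a constant $C$ with $h+C>0$, and for $s\in[0,1]$ put
\[
 h_s=sh-C(1-s),\qquad \gamma^s=e^{2h_s}\gamma_0,\qquad \beta^s=s\beta_1,\qquad \Ecal^s=\Ecal(\gamma^s,\beta^s).
\]
With the operators of $\gamma_0$ on the right,
\[
 \tfrac12e^{2h_s}\tr\Ecal^s=s\Div\beta_1+s^2|\beta_1|^2+s\Delta h-1 .
\]
This is convex in $s$. It is negative at $s=0$, and at $s=1$ by \eqref{eq:stable}. Hence $\tr\Ecal^s<0$ for all $s$. Fix $\mu>0$ so small that $N^s=\Ecal^s+\mu\gamma^s$ has negative trace for all $s$.

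Set $s=\epsilon v$ and $\kappa=1$ on $[0,\epsilon^{-1}]$, and define $\Rs$ by \eqref{eq:1}--\eqref{eq:3}. Here $\sigma=0$ and $\theta=2\epsilon(h+C)$, so
\[
 \Rs_{LL}=2\epsilon(h+C)+O(\epsilon^2),\qquad \Rs_{LA}=O(\epsilon),\qquad \Rs_{AB}=\mu\gamma^s_{AB}+O(\epsilon).
\]
For small $\epsilon$ the Schur complement of $\Rs_{LL}$ is $\mu\gamma^s+O(\epsilon)$. Thus $\Rs>0$.

\subsection{Assembly}
At $s=0$ we have $\beta=0$, $\gamma=r_0^2\gamma_0$ with $r_0=e^{-C}$, and $N=-\nu\gamma_0$ for a constant $\nu>0$. We may assume $\theta\nu<1$ there, by decreasing $\epsilon$.

In Schwarzschild of mass $mr_0/2$, the outgoing cone with $Lr=c$ constant has
\[
 \gamma=r^2\gamma_0,\qquad \theta=\frac{2c}r,\qquad \beta=0,\qquad N=-\frac{r-mr_0}c\,\gamma_0 .
\]
Attach the part $r_0/4\le r\le r_0$ of this cone before $s=0$, with $c$ chosen so that $N$ is continuous. At its end $\theta\nu=2(1-m)>1$. So only $\theta$ jumps in \eqref{eq:jump}, and it jumps downwards, as required. On this cone $\tr N<0$, and the sphere $r=r_0/2$ has the ratio in (b).

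Finally, boost the cone and the quasi-static stage by a factor $B$. Take $B$ so large that, at $s=1$, $N$ satisfies \eqref{eq:Nstart} and $\theta$ exceeds the value $\theta(-1)$ of Section~\ref{sec:last}. Translate $v$ so that this stage ends at $v=-1$, and use its final $N$ as $N(-1)$. Again \eqref{eq:jump} contains only a downward jump of $\theta$. This proves Proposition~\ref{prop:bridge}.\qed

\section{From null data to a spacetime}\label{sec:strip}

We use Luk's theorem \cite{Luk} in the following form. Smooth data satisfying the vacuum constraints on two compact null hypersurfaces, which meet in a sphere, have a unique smooth development in a one-sided neighbourhood of each entire hypersurface. Its width, and bounds for the derivatives of the solution, depend only on bounds for the data. By compactness and uniqueness, the solutions converge in $C^\infty$ when the data do. The affine gauge of \cite{Luk} is reached by reparametrising each generator.

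\begin{proof}[Proof of Theorem~\ref{thm:C}]
Propositions~\ref{prop:real} and~\ref{prop:bridge} give a smooth solution of the vacuum hierarchy on $[v_0,3]$ with $\tr N<0$. It equals the extremal horizon for $v\ge\frac14$, and it has a sphere which satisfies (iii) with $\varepsilon/2$.

For $(a,e)$ near $(1,0)$, consider in the ingoing chart of Kerr with parameters $(1,a)$ the sphere $S_{a,e}$ with $r=1-e$ and with the same $v_K$ as the sphere $v=3$. Parametrise the outgoing null hypersurface through $S_{a,e}$ affinely by $v\in[\frac14,3]$. We do this smoothly in $(a,e)$, and so that for $(a,e)=(1,0)$ we recover our horizon.

Take the seed of this hypersurface for $v\ge\frac12$ and our old seed for $v\le\frac14$, and interpolate in between. Keep $\kappa$, and solve the hierarchy backwards from the Kerr values on $S_{a,e}$. On the other null hypersurface through $S_{a,e}$, to its past, prescribe Kerr data.

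Solving towards the past gives a strip whose width is independent of $(a,e)$. Its metric depends continuously on $(a,e)$ in $C^\infty$. By uniqueness, its part with $v\ge\frac12$ is Kerr.

Now take $a\le1$ close to $1$, and $e$ small with $1-e<r_-$. In the Kerr part, the horizon $\{r=r_-\}$ lies strictly to the past of the data hypersurface. Continue its generators backwards. They stay strictly to the past, because the optical function defining the data hypersurface is monotone along causal curves. As $(a,e)\to(1,0)$, the null hypersurface which they sweep out converges smoothly to the original one. So it remains in the interior of the strip.

Let $\Hcal$ be its part from just after $v_0$ up to $v=2$. Foliate it by spheres close to the original ones, equal to the level sets of $v_K$ near the end. Since $b\le\frac14$, the final Kerr segment is long enough for (i), after a translation of $v_K$. Properties (ii) and (iii) are open conditions, so they hold when $(a,e)$ is close enough to $(1,0)$.
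\end{proof}

\section{Closing the centre}\label{sec:centre}

\subsection{The statement}
Write $B_r=\{|y|<r\}\subset\R^3$.

\begin{proposition}\label{prop:centre}
There are $m\in(0,\frac14)$ and $\varepsilon>0$ with the following property. Let $S_0$ be a sphere in a smooth vacuum spacetime whose data are $\varepsilon$-close in $C^4$ to \eqref{eq:schw}. Then there is a smooth metric $\bg$ on $\mathcal D=[-100,100]\times\R^3$, with coordinates $(t,y)$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\bg$ is vacuum for $|y|\le120$, and its components differ everywhere from those of the Minkowski metric by at most $10^{-3}$;
\item a neighbourhood of $\{0\}\times\partial B_1$ is isometric to a neighbourhood of $S_0$, with $L-\Lb$ pointing out of $B_1$.
\end{enumerate}
\end{proposition}

\subsection{The inputs}
Fix $s=\frac94$. We measure Cauchy data $\Psi=(g-\delta_{ij},k)$ in $H^s\times H^{s-1}$, and write the constraints as $\mathsf P\Psi=\mathsf N(\Psi)$, where $\mathsf P$ is the linearisation at the flat data. For small data on a bounded domain, the Sobolev product estimates give
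\begin{equation}\label{eq:prod}
 \|\mathsf N(\Psi)-\mathsf N(\Psi')\|_{H^{s-2}}\le C\big(\|\Psi\|+\|\Psi'\|\big)\|\Psi-\Psi'\|.
\end{equation}
We use three known results.

\emph{A solution operator} \cite[Lemma~2.2]{MOT}. Let $\Omega$ be an annulus and $O\Subset\Omega$ a ball. There is a linear operator $\mathsf S$, preserving $C_c^\infty(\Omega)$, with $\mathsf P\mathsf SF=F$ outside $O$. Both $\mathsf S$ and its commutators with derivatives are bounded from $H^{j-2}$ to $H^j\times H^{j-1}$ for every $j$. The cited lemma gives this on a dyadic annulus, once the ten moments of $F$ are removed by bumps in $O$. For a general annulus, use a partition of unity and move the bumps along a chain of overlapping dyadic annuli.

\emph{Obstruction-free gluing} \cite[Theorem~1.7 and Remark~1.9]{MOT}, which strengthens \cite{CR}. Let $\Psi$ be smooth vacuum data on $\{\frac34<|y|<\frac32\}$, with averaged energy $\mathbf E>0$. There is $c>0$ such that, if $\mathbf E<c$, and if $\|\Psi\|^2$ and the other nine averaged charges are smaller than $c\,\mathbf E$, then $\Psi$ extends to smooth vacuum data on $B_{3/2}$ with squared norm at most $C\mathbf E$. This is the cited theorem, rescaled and with flat inner data.

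\emph{Rough evolution} \cite{ST}; see also \cite{KR}. For $s>2$, quasilinear wave equations such as the reduced Einstein equations are solvable for a time that depends only on the $H^s\times H^{s-1}$ norm of the data, with $\partial\bg$ bounded in $L^2_tL^\infty_y$. By scaling and the energy estimate, sufficiently small smooth data have a smooth solution for $|t|\le100$, whose $H^s$ distance from Minkowski space is bounded by a constant times the norm of the data.

\subsection{Proof of Proposition~\ref{prop:centre}}
\emph{The collar.} The geodesics through $S_0$ with velocity $\nu=\frac12(L-\Lb)$ sweep out a spacelike collar, with induced metric $g=dx^2+\gamma_x$. At $x=0$,
\[
 \gamma_x=\gamma,\qquad \partial_x\gamma_x=\chi-N,\qquad k|_{TS_0}=\tfrac12(\chi+N),\qquad k(\nu,\cdot)|_{TS_0}=\beta,\qquad k(\nu,\nu)=0 .
\]
Regard $|y|=1+x$ as a polar coordinate. Let $\Psi_m=(g_m-\delta_{ij},0)$ be the static slice of Schwarzschild of mass $m$, in Gaussian coordinates based at $r=1$. It is $O(m)$ in every $C^j$ on $\{\frac14\le|y|\le1000\}$. We can write
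\[
 g-g_m=h_0+xh_1+x^2h_2,\qquad k=k_0+xk_1 .
\]
Here $h_0,h_1,k_0$ are independent of $x$ and are $O(\varepsilon)$ in $C^4$. The tensors $h_2,k_1$ are smooth but may be large.

Let $\eta$ be a cutoff which equals one on $[-1,1]$ and is supported in $[-2,2]$. Put
\[
 \tilde g=g_m+\eta(20x)(h_0+xh_1)+\eta(x/d)\,x^2h_2,\qquad \tilde k=\eta(20x)k_0+\eta(x/d)\,xk_1 .
\]
The terms containing $d$ have norm $O(d^{5/2-s})$. Choose $d$ so small that the resulting data $\tilde\Psi$ satisfy $\|\tilde\Psi-\Psi_m\|\le C\varepsilon$.

\emph{Restoring the constraints.} The error $F=\mathsf P\tilde\Psi-\mathsf N(\tilde\Psi)$ is smooth, is supported in $\{d\le|x|\le\frac1{10}\}$, and is $O(\varepsilon)$ in $H^{1/4}$. The same bound holds for its parts $F_\pm$ in $\{\pm x>0\}$, because multiplication by the indicator function of a ball is bounded on $H^{1/4}$. Let
\[
 \Omega_-=(1-\tfrac d2)\{\tfrac12<|y|<1\},\qquad \Omega_+=(1+\tfrac d2)\{1<|y|<500\},
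\]
with balls $O_-\subset B_{0.6}$ and $O_+\subset\{|y|>400\}$. By scaling, the operators $\mathsf S_\pm$ are bounded independently of $d$. By \eqref{eq:prod}, for small $m$ and $\varepsilon$ the equations
\[
 Z_\pm=-\mathsf S_\pm\big(F_\pm-\mathsf N(\tilde\Psi+Z_\pm)+\mathsf N(\tilde\Psi)\big)
\]
are solved by contraction, with $\|Z_\pm\|\le C\varepsilon$ and $Z_\pm$ supported in $\overline\Omega_\pm$.

The solutions are smooth. To see this, differentiate the iteration $j$ times. By the commutator bounds, the top-order term has a coefficient $C(m+\varepsilon)$ with $C$ independent of $j$, and the other terms are controlled by lower norms. By induction on $j$, the iterates are bounded in $H^{s+j}\times H^{s+j-1}$.

Thus $\tilde\Psi+Z_++Z_-$ are smooth vacuum data on $\{0.6<|y|<400\}$. They are $O(\varepsilon)$-close to $\Psi_m$, and they equal the original collar for $|x|<d/2$.

\emph{Filling in and evolving.} The averaged energy of $\Psi_m$ is $8\pi m+O(m^2)$, its other charges vanish, and its squared norm is $O(m^2)$. Choose first $m$ small and then $\varepsilon\ll m$. Obstruction-free gluing then gives smooth vacuum data on $B_{400}$, of norm $O(\sqrt m)$, which contain the collar.

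Cut them off outside $B_{300}$ and solve the reduced equations. The solution is vacuum in the domain of dependence of $B_{300}$, which gives (a) for small $m$. Local uniqueness for the Cauchy problem gives (b).\qed

\subsection{The centre contains no trapped surface}
\begin{lemma}\label{lem:volume}
The future domain of dependence $D^+(B_1)\subset\mathcal D$ contains no closed trapped surface. The same holds with the time orientation reversed.
\end{lemma}
\begin{proof}
By (a), null curves have coordinate speed between $0.9$ and $1.1$. A closed trapped surface $S\subset D^+(B_1)$ therefore lies in $\{0\le t\le2,\ |y|\le1\}$, and $J^+(S)$ lies in the vacuum region.

Let $n$ range over the future null normal directions of $S$. Let $Y(t,n)\in\R^3$ be the position at time $t$ of the corresponding geodesic, and let $J(t,n)$ be the $\bg$-area Jacobian of $Y(t,\cdot)$. For $t>2$, let $G_t$ be the set of $n$ whose geodesic does not meet $S$ again and stays in $\partial J^+(S)$ up to time $t$. These sets decrease with $t$, and every point of $\partial J^+(S)$ at time $t$ comes from $G_t$. By Raychaudhuri's equation, $J$ is nonincreasing along these geodesics. Hence
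\[
 V(t)=\int_{G_t}J(t,n)\,dn
\]
is nonincreasing. Each geodesic is $\bg$-orthogonal to the cross-sections, so by (a) the Euclidean Jacobian of $(t,n)\mapsto Y(t,n)$ lies between $J/2$ and $2J$.

The map $Y$ is injective on $[3,4]\times G_5$. Indeed, $\partial J^+(S)$ is a graph over its spatial projection, and distinct generators leave it once they meet. The image lies in $B_6$. Therefore $V(5)\le2|B_6|$.

On the other hand, every vertical line with $10\le|y|\le50$ meets $\partial J^+(S)$ at a time between $5$ and $60$. So
\[
 |B_{50}|-|B_{10}|\le2\int_5^{60}V(t)\,dt\le220\,|B_6| .
\]
This says $124000\le47520$, a contradiction.
\end{proof}

\section{The black hole spacetimes}\label{sec:global}

Fix $m$ and $\varepsilon$ as in Proposition~\ref{prop:centre}, and let $a\in(a_0,1]$, with $a_0$ as in Theorem~\ref{thm:C} and close to $1$. Glue $\mathcal D$, rescaled by a constant, to a thin neighbourhood of $\Hcal$ near $S_0$. From now on the \emph{time orientation is reversed}, and $t$ increases towards the new future.

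The Kerr isometry $(t,\varphi)\mapsto(-t,-\varphi)$ turns the Kerr end of $\Hcal$ into the piece $\{r=r_-,\ |u_K|\le2\}$ of the outgoing chart. This is part of the future boundary of the block $\{0<r<r_-\}$. In that block $v_K=u_K+2r_*$, where $r_*'=(r^2+a^2)/\Delta$ and $\Delta=(r-r_+)(r-r_-)$. Put $\varrho^2=r^2+a^2\cos^2\vartheta$.

\subsection{Two functions near the horizon}
Label the spheres of $\Hcal$ by a future increasing parameter $u$, equal to $u_K$ on the Kerr end, with $S_0=\{u=u_1\}$. Extend $u$ to the optical function whose level sets are the null hypersurfaces through these spheres transversal to $\Hcal$. On $\Hcal$ their future generators are multiples of $-\Lb$. By Theorem~\ref{thm:C}(ii), they have \emph{positive expansion} near $\Hcal$.

In Kerr, $u-u_K$ is stationary. So $u$ extends, with positive expansion, to a neighbourhood $\{|r-r_-|<e_0\}$ of the whole horizon in the outgoing chart.

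Next let $f$ be a future increasing defining function of $\Hcal$. Since $\Hcal$ is null, $\bg^{-1}(df,df)=\mu f$ with $\mu$ smooth. On the Kerr end take $f=(r-r_-)e^{-u_K}$. Then
\[
 \varrho^2e^{2u_K}\,\bg^{-1}(df,df)=\Delta+2(r^2+a^2)(r-r_-)+a^2\sin^2\!\vartheta\,(r-r_-)^2,
\]
so $\mu>0$ on the horizon for $a$ close to $1$. Replacing $f$ by $e^hf$ changes $\mu$ on $\Hcal$ to $e^h\big(\mu+2(\nabla f)h\big)$, and $\nabla f$ is tangent to the generators. By choosing $h$ along the generators, we can therefore keep this formula for $f$ on $|u|\le\frac32$ and have $\mu>0$ on all of $\Hcal$. Then $f$ is a temporal function where it is small and negative.

\subsection{The initial slice}
Let $\epsilon>0$ be small. Along $\Hcal$ the slice will be $\{f=-\epsilon\}$.

\emph{The outer part.} For $|u_K|\le1$ this hypersurface is a graph $v_K=F(r)$ in the block $r<r_-$. Its inner edge is at $r_1=r_--\epsilon\exp(1)$. Such a graph is spacelike if and only if
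\[
 a^2-2(r^2+a^2)F'+\Delta F'^2<0 .
\]
This holds for $F'=1$ whenever $r>0$. Where $\Delta>0$ the condition is convex in $F'$, and it also holds for $F'=r_*'$. So we can continue $F$ to all $r\ge r_1$, with $F'=1$ near $[r_-,r_+]$ and $F'=r_*'$ for large $r$. The graph crosses the event horizon and ends as a Boyer--Lindquist slice. In the ingoing chart, put
\[
 \Mcal_K=\{r>r_1,\ v_K\ge F(r)\}\setminus\{r<r_-,\ u\ge0\}.
\]

\emph{The inner part.} Let $\Mcal_B=D^+(B_1)\subset\mathcal D$. Near $S_0$ it is the set $\{t\ge0,\ f<0\}$. Fix $u_2>u_1$ so close to $u_1$ that $\{t\ge0,\ f\le0,\ u\le u_2\}$ is a compact subset of the region where $\mathcal D$ and the neighbourhood of $\Hcal$ are identified. For small $\epsilon$ we have $t>0$ on $\{u=u_2,\ |f|\le\epsilon\}$. Put
\[
 \Mcal_S=\{-\tfrac12<u\le u_2,\ -\epsilon\le f<0\},\qquad \Mcal=\Mcal_K\cup\Mcal_S\cup\Mcal_B .
\]
The first two pieces agree where $-\frac12<u<0$.

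Near $S_0$, $\Mcal$ is the set $\{f<0,\ \max(t,f+\epsilon)\ge0\}$. We smooth the corner by a regularised maximum, which is again a temporal function, and include the added points in $\Mcal_S$. The past boundary $\Sigma$ of $\Mcal$ is then a smooth spacelike hypersurface in a vacuum spacetime. It consists of a ball, an annulus and the Kerr end. So it is complete and diffeomorphic to $\R^3$.

\subsection{The maximal development}
\emph{$\Sigma$ is a Cauchy surface of $\Mcal$.} Follow a past inextendible causal curve. If it starts in $\Mcal_B$, it reaches $B_1$, where it either meets $\Sigma$ or continues in $\Mcal_S$. In $\Mcal_S$ the function $f$ decreases and $u$ does not increase, so the curve meets $\Sigma$ or enters $\Mcal_K$. In $\Mcal_K$ it cannot return to $u=0$. There the Kerr--Schild time $v_K-r$ decreases and is bounded below, and the coordinate speed is bounded. So the curve stays in a compact set until it meets $\Sigma$.

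\emph{The future boundary.} Let $\Ccal$ be the union of three sets:
\begin{itemize}
\item the Kerr Cauchy horizon $\{r=r_-,\ v_K=+\infty\}$, up to $u=0$, in the maximal analytic extension;
\item the part $0\le u\le u_1$ of $\Hcal$;
\item the Cauchy horizon of $B_1$ in $\mathcal D$, whose closure is compact.
\end{itemize}
For $a<1$ the first set runs through the inner bifurcation sphere. Thin neighbourhoods of the three sets fit together to a smooth vacuum extension of $\Mcal$, and $\Ccal$ is the future boundary of $\Mcal$ in it. The closure of $\Mcal\setminus\Mcal_K$ is compact, which gives (iii).

A future causal curve which leaves $\Mcal_K$ never returns. It stays in this compact set, where $u+f$ and then $t$ are temporal functions. If it is inextendible in $\Mcal$, it therefore has an endpoint on $\Ccal$.

Now consider a causal geodesic which stays in $\Mcal_K$. In the maximal analytic extension of Kerr, only geodesics that reach the ring singularity are incomplete \cite{Car,ON}. Since $r>r_1>0$, our geodesic is complete or has an endpoint in the closure of $\Mcal_K$. If it is inextendible in $\Mcal$, that endpoint lies on $\Ccal$. This gives (ii) for $\Mcal$.

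\emph{Maximality.} Every $q\in\Ccal$ lies in the causal future of a point of the Kerr Cauchy horizon, as one sees by following generators backwards. So $v_K$ is unbounded on $I^-(q)\cap\Mcal_K$. Following the ingoing principal null geodesics $v_K=\mathrm{const}$ backwards shows that $I^-(q)\cap\Sigma$ is unbounded.

Suppose the maximal future development contained a point $p\notin\Mcal$. Take a timelike geodesic from $\Sigma$ to $p$. Its initial part in $\Mcal$ is inextendible in $\Mcal$ and incomplete, so it ends on $\Ccal$ in our extension. Its past therefore meets $\Sigma$ in an unbounded set. But that set lies in the compact set $J^-(p)\cap\Sigma$, a contradiction. Hence $\Mcal$ is the maximal future development.

The set $\Mcal_K\cap\{r>r_+\}$ is the whole future of the slice in the Kerr exterior, and no future causal curve enters it from the rest of $\Mcal$. This gives (i).

For $a<1$, the Boyer--Lindquist spheres with $r_-<r<r_+$ are trapped, and $\Mcal$ contains such spheres. This completes the proof of Theorem~\ref{thm:B}.\qed

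\subsection{Absence of trapped surfaces}
Let $a=1$, and suppose that $S\subset\Mcal$ is a closed trapped surface. We use the maximum principle in the following form. Let $U$ be a future increasing function with $dU\neq0$, and let $U|_S$ have a local minimum at $q$. If the level set of $U$ through $q$ is a null hypersurface, then its expansion at $q$ is negative. Indeed, its generator $-\nabla U$ is a null normal of $S$ at $q$, and $\Delta_SU(q)\ge0$ says that the expansion of $S$ is at least that of the level set.

\emph{$S$ does not meet the exterior.} In Boyer--Lindquist coordinates on $\{r>1\}$ put
\[
 U=t-\int\frac{\sqrt Q}{\Delta}\,dr-\sin\vartheta,\qquad Q=(r^2+1)^2-\Delta=r^4+r^2+2r .
\]
Off the axis this is an optical function; compare \cite{Hay}. The expansion of its level sets is
\[
 -\Box U=\frac1{\varrho^2}\Big(\frac{2r^3+r+1}{\sqrt Q}+\frac1{\sin\vartheta}-2\sin\vartheta\Big)>0,
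\]
because the first term in the bracket exceeds $1$ and the other two add up to at least $-1$.

As $U\to+\infty$ at the event horizon, $U$ would attain a minimum on $S\cap\{r>1\}$. The minimum is not on the axis. There the axis is a timelike two-surface, so $S$ has a tangent direction transversal to it, and along this direction $-\sin\vartheta$ has a concave corner. Off the axis a minimum contradicts the maximum principle.

\emph{$S$ does not meet the event horizon.} Otherwise $-r$ would have a local minimum on $S$ at a point of the event horizon, whose expansion is zero.

\emph{$S$ lies in the centre.} Let $\mathcal V$ be the part of the black hole interior where $u$ is defined and $u<u_2$. It contains $\Mcal_K\cap\{r<1\}$, since $r>r_1>1-e_0$ there, and the rest of the interior lies in $\Mcal_B$. By the choice of $u_2$, the function equal to $u$ on $\mathcal V$ and to $u_2$ elsewhere is continuous on the interior. If $S$ met $\mathcal V$, this function would attain its minimum on $S$ at a point of $\mathcal V$. That is impossible, since the level sets of $u$ have positive expansion there.

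Hence $S\subset\Mcal_B$, which contradicts Lemma~\ref{lem:volume}. This proves (iv) and completes the proof of Theorem~\ref{thm:A}.\qed

\end{document}
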